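\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sh}{\mathrm{sh}}

\begin{document}

\title{\bf Cremona groups and $p$-subgroup complexes}
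\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $k$ be a field and $G$ a finite group. How few variables are needed
if $G$ is to act faithfully by rational substitutions? The question has
two standard forms. One asks for the least $d$ such that $G$ embeds in
the Cremona group $\Cr_d(k)$ of $k$-automorphisms of $k(t_1,\dots,t_d)$.
The other asks for the essential dimension $\ed_k(G)$ of Buhler and
Reichstein \cite{BR}. This is the least transcendence degree of a
$G$-stable subfield of $k(W)$ on which $G$ acts faithfully, where $W$ is
a faithful representation.

For the Cremona group over $\bC$ there are classifications when $d=2$
\cite{DI} and, for simple groups, when $d=3$ \cite{Prokhorov}. In
arbitrary dimension the explicit bounds come from subgroups of prime
power order. Koll\'ar and Zhuang \cite{KZ} showed that an abelian
$\ell$-group acting faithfully on a complex rationally connected variety
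of dimension $d$ has rank at most $\ell d/(\ell-1)$. The problem of
finding the largest symmetric group $S_n$ acting on such a variety was
studied by Esser, Ji and Moraga \cite{EJM}. The bound on ranks gives
$n\le 4d+1$, and we know of no better estimate in the literature even
for $\Cr_d(\bC)$.

In characteristic $p$ the first groups to consider are those of Lie type
in the same characteristic. An algebraic subgroup of $\Cr_d$ has rank at
most $d$ \cite{Demazure}, and one would like to know whether the same is
true of a finite group of Lie type. For instance, can the action of
$\PSL_n(\bF_q)$ on $\bP^{n-1}$ be improved on? Subgroups of order prime
to $p$ say little about this when $q$ is small, and the same difficulty
arises for essential dimension. If $q>2$ and $\bF_q\subseteq k$, the
diagonal matrices show that $\ed_k(\GL_n(\bF_q))=n$. If $q=2$ there are
no nontrivial diagonal matrices, and over $\overline{\bF}_2$ the
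essential dimension of $\GL_n(\bF_2)$ at any one prime is at most $n/2$.
The Sylow $2$-subgroup is very large, but by a theorem of Reichstein and
Vistoli \cite{RV} the essential dimension at $2$ is only $1$.

We show in this paper that the way the $p$-subgroups of $G$ fit together
bounds the dimension from below in both problems. Suppose that $k$ has
characteristic $0$ or $p$, and that $G\subseteq\Cr_d(k)$ or
$\ed_k(G)\le d$. We prove that the poset of nontrivial $p$-subgroups of
$G$ has no reduced cohomology mod $p$ in degrees $\ge d$. We also prove
that a subset of $G$ generates a $p$-group as soon as any $d+1$ of its
elements do. Both statements are special cases of Theorem
\ref{thm:main}, which has the following consequences.
\begin{itemize}
\item A finite group of Lie type of characteristic $p$ and relative rank
  $r$ embeds in $\Cr_d(k)$ only if $r\le d$. If $\bF_q\subseteq k$, then
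  $\PSL_n(\bF_q)$ embeds in $\Cr_d(k)$ \emph{if and only if} $d\ge n-1$.
\item If $k$ has characteristic $2$ then $\ed_k(\GL_n(\bF_2))=n-1$.
\item If $S_n$ embeds in $\Cr_d(\bC)$ then $n\le 2d+2$.
\end{itemize}
The first two answer the questions above for all $n$ and $q$. The third
halves the previous bound but does not close the gap, since the standard
construction only embeds $S_{d+3}$ in $\Cr_d$, for $d\ge2$. Nor does it
apply to arbitrary rationally connected varieties. Our theorem is also
vacuous when $G$ is itself a $p$-group, so it does not bear on Ledet's
conjecture on $\ed_k(\bZ/p^n)$, for which see \cite{Shukla}.

The proof is Smith theory for \'etale cohomology with coefficients in
$\bF_p$, on schemes of characteristic $p$. This cohomology vanishes above
the dimension, rather than above twice the dimension, and that accounts
for the sharp bounds. We take a limit over all models of a function
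field, so no resolution of singularities is needed and inseparable maps
cause no trouble. Several ingredients are borrowed. The treatment of free
actions is the argument by which Crew \cite{Crew} and Abe and Crew
\cite[\S2]{AC} obtain perfect complexes over a group ring. Smith theory
for regular actions in \'etale cohomology can be found in Serre
\cite{Serre} and Illusie and Zheng \cite{IZ}. The comparison of a
singular set with the poset of $p$-subgroups is due to Brown
\cite{Brown}, and the use of Helly's theorem with a cycle of elementary
matrices follows Farb \cite{Farb}. Brosnan, Reichstein and Vistoli
\cite{BRV} used reduction modulo a prime dividing $|G|$ to study
essential dimension in characteristic $0$.

\section{Acyclic Function Fields}
\label{sec:acyclic}

In this section $p$ is a prime, $k$ is an algebraically closed field, and
$V$ is a valuation ring of $k$ whose residue field $\kappa$ has
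characteristic $p$. The field $\kappa$ is then algebraically closed. We
allow $V=k$ when $k$ has characteristic $p$. For a scheme $X$ we write
$H^m(X)$ for $H^m_{\mathrm{et}}(X,\bF_p)$.

Let $K$ be a finitely generated extension of $k$. A \emph{model} of $K$
is an integral projective $V$-scheme $\cX$ whose function field is
identified with $K$ as a $V$-algebra. We denote its special fiber
$\cX\otimes_V\kappa$ by the corresponding roman letter $X$. The graded
pieces of a homogeneous coordinate ring of $\cX$ are finitely generated
torsion-free $V$-modules, and so are free. Comparing Hilbert polynomials,
we see that $\dim X$ is the transcendence degree of $K/k$.

Any $K$-point of a projective $V$-scheme extends to a morphism from a
model, and by taking the closure of a graph we can make this model
dominate a given one. In particular the models of $K$ form a cofiltered
system. If a finite group $G$ acts on $K$ by $k$-automorphisms, a
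\emph{$G$-model} is a model on which the action is regular. These are
cofinal: take the closure of $\Spec K$ in the product of the translates
of a given model. For a subgroup $H\subseteq G$ we denote by $X^H$ the
fixed locus of $H$ in $X$, with its reduced structure. Its points are
the $x\in X$ such that $H$ fixes $x$ and acts trivially on the residue
field of $x$.

Suppose we are given a compatible family of points $x\in X$, where $\cX$
runs through a cofinal set of models. Then
\begin{equation}\label{eq:valuation}
  \cO=\bigcup_{\cX}\cO_{\cX,x}
\end{equation}
is a valuation ring of $K$, because each $f\in K$ defines a morphism to
$\bP^1_V$ on some model. Its residue field is the union of the residue
fields of the points $x$, and has characteristic $p$.

\begin{defn}
  A cofiltered system $(X_\lambda)$ of $\kappa$-schemes is
  \emph{acyclic} if $\varinjlim H^0(X_\lambda)=\bF_p$ and
  $\varinjlim H^m(X_\lambda)=0$ for $m>0$. The field $K$ is
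  \emph{acyclic} if the special fibers of its models form an acyclic
  system.
\end{defn}

\begin{thm}\label{thm:fixed}
  Let $G$ be a finite group of $k$-automorphisms of
  $L=k(t_1,\dots,t_N)$, and let $P$ be a $p$-subgroup of $G$. As $\cY$
  runs through the $G$-models of $L$, the schemes $Y^P$ form an acyclic
  system.
\end{thm}

We first reduce this to the case $P=1$, using the following standard
bound.

\begin{lemma}\label{lemma:vanishing}
  Let $X$ be a projective $\kappa$-scheme of dimension at most $d$, let
  $Z\subseteq X$ be closed, and let $j$ be the inclusion of its
  complement. Then $H^m(X,j_!\bF_p)=0$ for $m>d$. Consequently
  $H^m(X)=0$ for $m>d$, and $H^m(X)\to H^m(Z)$ is surjective for
  $m\ge d$.
\end{lemma}
\begin{proof}
  If $\cI$ is the ideal of $Z$ and $F$ is the $p$th power map, the
  sequence of \'etale sheaves
  \[
    0\to j_!\bF_p\to\cI\xrightarrow{\,F-1\,}\cI\to0
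  \]
  is exact. Each $H^m(X,\cI)$ is a vector space of finite dimension over
  the algebraically closed field $\kappa$, and $F$ is $p$-linear, so
  $F-1$ is surjective on it. Thus $H^m(X,j_!\bF_p)$ injects into
  $H^m(X,\cI)$, which vanishes for $m>d$. The other assertions follow by
  taking $Z$ empty, and from the long exact sequence of the pair
  $(X,Z)$.
\end{proof}

\begin{lemma}\label{lemma:smith}
  Let $(X_\lambda)$ be an acyclic system of projective $\kappa$-schemes
  of dimension at most $d$, with compatible actions of a finite
  $p$-group $P$. Then $(X_\lambda^P)$ is acyclic.
\end{lemma}
\begin{proof}
  If $C\subseteq P$ is central of order $p$, then $X_\lambda^P$ is the
  fixed locus of $P/C$ on $X_\lambda^C$. By induction we may therefore
  assume that $P$ has order $p$.

  Let $X$ be one of the $X_\lambda$. Let $j:U\to X$ be the complement of
  $X^P$, let $\pi:X\to X/P$ be the quotient, and let
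  $\bar\jmath:U/P\to X/P$ be the induced open immersion. Since
  $U\to U/P$ is finite \'etale and Galois with group $P$, every stalk of
  $\pi_*j_!\bF_p$ is a free $\bF_p[P]$-module of rank $0$ or $1$. Hence
  this sheaf has no higher $P$-cohomology, and its sheaf of invariants
  is $\bar\jmath_!\bF_p$. Writing $H_P$ for equivariant \'etale
  cohomology, we get
  \[
    H^m_P(X,j_!\bF_p)\simeq H^m(X/P,\bar\jmath_!\bF_p),
  \]
  which is zero for $m>d$ by Lemma \ref{lemma:vanishing}. So the
  restriction map $H^m_P(X)\to H^m_P(X^P)$ is bijective for $m>d$.

  Fix $m>d$ and pass to the limit over $\lambda$. Since $(X_\lambda)$ is
  acyclic, the spectral sequences
  $H^a(P,H^b(X_\lambda))\Rightarrow H^{a+b}_P(X_\lambda)$ show that
  $\varinjlim H^m_P(X_\lambda)=H^m(P,\bF_p)$. Since $P$ acts trivially
  on $X_\lambda^P$, the K\"unneth formula now gives
  \[
    H^m(P,\bF_p)\simeq\bigoplus_{b=0}^{d}
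    H^{m-b}(P,\bF_p)\otimes\varinjlim H^b(X_\lambda^P).
  \]
  Every $H^a(P,\bF_p)$ with $a\ge0$ has dimension one, so
  $\bigoplus_b\varinjlim H^b(X_\lambda^P)$ has dimension one. In
  particular no $X^P_\lambda$ is empty. The constants then give a
  nonzero class in degree $0$, and the lemma follows.
\end{proof}

The case $P=1$ will be treated one variable at a time. If $\cO$ is a
valuation ring with fraction field $K$, an \emph{$\cO$-line} will mean a
flat projective $\cO$-scheme whose generic fiber is identified with
$\bP^1_K$. Such a scheme is integral, and its fibers have dimension one.
Morphisms of $\cO$-lines are required to be the identity on the generic
fiber.

\begin{lemma}\label{lemma:lines}
  Let $\cO$ be a valuation ring of residue characteristic $p$, let
  $\Omega$ be an algebraic closure of its residue field, and let $\cC$
  be an $\cO$-line. Then $H^0(\cC_\Omega)=\bF_p$ and
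  $H^m(\cC_\Omega)=0$ for $m\ge2$. Moreover there is a morphism of
  $\cO$-lines $\cC'\to\cC$ such that
  $H^1(\cC_\Omega)\to H^1(\cC'_\Omega)$ is zero.
\end{lemma}
\begin{proof}
  The vanishing for $m\ge2$ follows from Lemma \ref{lemma:vanishing}.
  Let $\cO^\sh$ be the strict henselization of $\cO$ with respect to
  $\Omega$. It is a normal domain, and we denote its fraction field by
  $K^\sh$. The scheme $\cC^\sh=\cC\otimes_\cO\cO^\sh$ is flat over
  $\cO^\sh$ with integral generic fiber, so it is integral. By proper
  base change \cite[Exp.~XII]{SGA4} we have
  $H^m(\cC^\sh)\simeq H^m(\cC_\Omega)$, which proves the assertion about
  $H^0$.

  Let $\alpha\in H^1(\cC^\sh)$. Since $\bP^1$ is geometrically simply
  connected, the restriction of $\alpha$ to $\bP^1_{K^\sh}$ comes from a
  class $\beta\in H^1(\Spec K^\sh)$. The point $0$ of $\bP^1_{K^\sh}$
  extends to a section of $\cC^\sh$, so $\beta$ comes from
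  $H^1(\Spec\cO^\sh)=0$. Thus $\alpha$ is generically trivial.

  Let $\cC^\nu$ be the normalization of $\cC$. As $\cO^\sh$ is
  ind-\'etale over $\cO$, the integral scheme
  $\cC^\nu\otimes_\cO\cO^\sh$ is normal. A generically trivial finite
  \'etale torsor on a normal integral scheme is trivial, so $\alpha$
  vanishes on $\cC^\nu\otimes_\cO\cO^\sh$. Now $\cC^\nu$ is the
  cofiltered limit of the integral schemes $\cC'$ that are finite and
  birational over $\cC$, and each of these is an $\cO$-line. \'Etale
  cohomology commutes with this limit, so $\alpha$ vanishes on some
  $\cC'\otimes_\cO\cO^\sh$. Since $H^1(\cC_\Omega)$ is finite, one
  $\cC'$ serves for all $\alpha$.
\end{proof}

\begin{prop}\label{prop:one-variable}
  If $K$ is acyclic then so is $K(t)$.
\end{prop}
\begin{proof}
  Call a \emph{pair} a flat $V$-morphism $\cY\to\cX$ from a model of
  $K(t)$ to a model of $K$ which induces the inclusion
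  $K\subseteq K(t)$ and has generic fiber $\bP^1_K$.

  We claim that any models $\cX_1$ of $K$ and $\cY_1$ of $K(t)$ are
  dominated by a pair. After modifying $\cY_1$ we may assume that it
  maps to $\cX_1$ and that $t$ defines a morphism $\cY_1\to\bP^1_V$. The
  generic fiber of $\cY_1\to\cX_1$ is then $\bP^1_K$. Embed $\cY_1$ in
  $\bP^n\times\cX_1$. The generic fiber defines a $K$-point of a Hilbert
  scheme of $\bP^n$, and this point extends to a model $\cX$ dominating
  $\cX_1$. The pullback $\cY$ of the universal family is flat over $\cX$
  with integral generic fiber. It is therefore integral and dominates
  $\cY_1$, which proves the claim. It follows that the pairs form a
  cofiltered system, and that we may use it to compute the limits for
  both $K$ and $K(t)$.

  For a pair $\mu$ let $f_\mu:Y_\mu\to X_\mu$ be the morphism of special
  fibers, and let $\cF_\mu$ be the constructible sheaf
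  $R^1f_{\mu*}\bF_p$. Every point of $X_\mu$ is the center on $\cX_\mu$
  of a valuation ring $\cO$ of $K$, and
  $\cY_\mu\times_{\cX_\mu}\Spec\cO$ is an $\cO$-line. So Lemma
  \ref{lemma:lines} and proper base change show that
  $f_{\mu*}\bF_p=\bF_p$ and that $R^if_{\mu*}\bF_p=0$ for $i\ge2$. We
  obtain exact sequences
  \[
    H^{m-2}(X_\mu,\cF_\mu)\to H^m(X_\mu)\to H^m(Y_\mu)
    \to H^{m-1}(X_\mu,\cF_\mu)
  \]
  which are functorial in $\mu$. It is thus enough to find, for each
  $\mu$, a pair $\nu$ dominating $\mu$ such that the natural map
  $\cF_\mu|_{X_\nu}\to\cF_\nu$ is zero.

  Let $E_\nu\subseteq X_\nu$ be the set of points where the stalk of
  this map is nonzero. The $E_\nu$ are constructible and form a
  cofiltered system. They are compact in the constructible topology, so
  if none is empty there is a compatible family of points
  $x_\nu\in E_\nu$. Let $\cO$ be the valuation ring
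  \eqref{eq:valuation} of this family, let $\Omega$ be an algebraic
  closure of its residue field, and put
  $\cC_\nu=\cY_\nu\times_{\cX_\nu}\Spec\cO$. By the choice of the
  $x_\nu$, the map $H^1(\cC_{\mu,\Omega})\to H^1(\cC_{\nu,\Omega})$ is
  nonzero for every $\nu$.

  On the other hand, choose $\cC'\to\cC_\mu$ as in Lemma
  \ref{lemma:lines} and embed $\cC'$ in some $\bP^r_\cO$. The generic
  point of $\cC'$ gives a $K(t)$-point of $\bP^r_V$, which extends to a
  morphism $\cY_\nu\to\bP^r_V$ for some $\nu$ dominating $\mu$. As
  $\cC_\nu$ is integral, the resulting map $\cC_\nu\to\bP^r_\cO$ factors
  through $\cC'$. Then $\cC_\nu\to\cC_\mu$ factors through $\cC'$, and
  $H^1(\cC_{\mu,\Omega})\to H^1(\cC_{\nu,\Omega})$ is zero. This
  contradiction shows that some $E_\nu$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
  The only model of $k$ is $\Spec V$, so $k$ is acyclic. By Proposition
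  \ref{prop:one-variable} and induction, $L$ is acyclic. The $G$-models
  of $L$ are cofinal and their special fibers have dimension $N$, so
  Lemma \ref{lemma:smith} applies.
\end{proof}

\section{The main theorem}

Let $G$ be a finite group and $\cH=(H_i)_{i\in I}$ a nonempty finite
family of $p$-subgroups of $G$. For $J\subseteq I$ denote by $H_J$ the
subgroup generated by the $H_j$ with $j\in J$. The nonempty sets $J$ for
which $H_J$ is a $p$-group are the simplices of a simplicial complex,
which we call $\Delta(\cH)$. The next lemma, stated in the notation of
Section \ref{sec:acyclic}, relates this complex to fixed loci.

\begin{lemma}\label{lemma:inertia}
  Suppose $G$ acts faithfully on $K$. There is a $G$-model $\cX$ of $K$
  such that $X^{H_J}$ is empty whenever $H_J$ is not a $p$-group.
\end{lemma}
\begin{proof}
  There are finitely many $J$, and if $X^{H_J}$ is empty then the same
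  holds for any $G$-model dominating $\cX$. So it suffices to show that
  $H=H_J$ is a $p$-group if $X^H$ is nonempty for every $G$-model.

  In that case compactness gives a compatible family of points
  $x\in X^H$. The group $H$ preserves the valuation ring $\cO$ of
  \eqref{eq:valuation} and acts trivially on its residue field
  $\kappa(\cO)$. The rest is classical ramification theory
  \cite[Ch.~VI \S12]{ZS}. Being finite, $H$ acts trivially on the
  ordered value group, so $\sigma(f)/f$ is a unit of $\cO$ for all
  $\sigma\in H$ and $f\in K^\times$. For fixed $f$, its residue class
  defines a homomorphism $H\to\kappa(\cO)^\times$. This homomorphism is
  trivial, because $H$ is generated by $p$-subgroups and
  $\kappa(\cO)^\times$ has no $p$-torsion.

  Suppose some $\sigma\in H$ has prime order $\ell\ne p$. By
  faithfulness there is a $g\in K$ with $f=\sigma(g)-g\ne0$. Then
  $\sum_{i=0}^{\ell-1}\sigma^i(f)/f$ is zero, while its residue class is
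  $\ell\neq0$. This is absurd, so $H$ is a $p$-group.
\end{proof}

\begin{thm}\label{thm:main}
  Let $p$ be a prime and $k$ any field of characteristic $0$ or $p$. Let
  $G$ be a finite group of $k$-automorphisms of $L=k(t_1,\dots,t_N)$.
  Suppose that $G$ acts faithfully on a $G$-stable field $K$, with
  $k\subseteq K\subseteq L$, of transcendence degree $d$ over $k$. Then
  for every nonempty finite family $\cH$ of $p$-subgroups of $G$,
  \[
    \widetilde H^m(\Delta(\cH),\bF_p)=0\qquad\text{for all }m\ge d.
  \]
  In particular this holds if $G\subseteq\Cr_d(k)$ or if
  $\ed_k(G)\le d$.
\end{thm}
\begin{proof}
  Write $\Delta=\Delta(\cH)$. If $d=0$ then $K=k$, the group $G$ is
  trivial and $\Delta$ is a simplex. So we assume $m\ge d\ge1$.
  Tensoring $K$ and $L$ with an algebraic closure of $k$ preserves the
  hypotheses, so we may take $k$ algebraically closed. If $k$ has
  characteristic $p$ put $V=k$. Otherwise let $V$ be a valuation ring of
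  $k$ dominating $\bZ_{(p)}$. We are now in the situation of Section
  \ref{sec:acyclic}.

  Choose a $G$-model $\cX$ of $K$ as in Lemma \ref{lemma:inertia}. Let
  $\cY$ run through the $G$-models of $L$ for which the inclusion
  $K\subseteq L$ is induced by a morphism $\cY\to\cX$. These are
  cofinal, and the morphisms are equivariant. If $T$ is $X$ or one of
  the $Y$, put
  \[
    T_\cH=\bigcup_{i\in I}T^{H_i}.
  \]
  The intersection of the $T^{H_j}$ for $j\in J$ is $T^{H_J}$, and this
  is empty unless $J$ is a simplex of $\Delta$. After ordering $I$, the
  Mayer--Vietoris spectral sequence of this closed cover therefore reads
  \[
    E_1^{a,b}=\bigoplus_{J\in\Delta,\ |J|=a+1}H^b(T^{H_J})
    \Longrightarrow H^{a+b}(T_\cH).
  \]
  The constant sections define a morphism from the simplicial cochain
  complex of $\Delta$ to the row $E_1^{\bullet,0}$. Composing with the
  edge map, we get
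  \[
    c_T:H^m(\Delta,\bF_p)\to H^m(T_\cH).
  \]
  These maps are compatible with pullback along $Y\to X$ and along the
  transition morphisms between the $Y$.

  For $J\in\Delta$ the system $(Y^{H_J})$ is acyclic by Theorem
  \ref{thm:fixed}. In the limit over $\cY$ the page $E_1$ thus reduces
  to the cochain complex of $\Delta$, placed in the row $b=0$. Hence
  \begin{equation}\label{eq:nerve}
    \varinjlim c_Y:H^m(\Delta,\bF_p)\to\varinjlim H^m(Y_\cH)
  \end{equation}
  is an isomorphism. Consider now the commutative square
  \[
    \begin{array}{ccc}
      H^m(X)&\longrightarrow&H^m(X_\cH)\\[2pt]
      \big\downarrow&&\big\downarrow\\[2pt]
      \varinjlim H^m(Y)&\longrightarrow&\varinjlim H^m(Y_\cH).
    \end{array}
  \]
  Since $\dim X=d\le m$, the top arrow is surjective by Lemma
  \ref{lemma:vanishing}. The group at the lower left is zero by Theorem
  \ref{thm:fixed} with $P=1$. So the right vertical arrow is zero. But
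  the isomorphism \eqref{eq:nerve} is the composite of $c_X$ with this
  arrow, and therefore $H^m(\Delta,\bF_p)=0$.
\end{proof}

Let $\cS_p(G)$ denote the poset of nontrivial $p$-subgroups of $G$.

\begin{cor}\label{cor:helly}
  Let $k$, $G$ and $d$ be as in Theorem \ref{thm:main}.
  \begin{itemize}
  \item[(i)] A subset of $G$ generates a $p$-group if each of its
    subsets with at most $d+1$ elements does.
  \item[(ii)] $\widetilde H^m(\cS_p(G),\bF_p)=0$ for all $m\ge d$.
  \end{itemize}
\end{cor}
\begin{proof}
  If (i) fails for some set, choose a minimal subset
  $\{g_1,\dots,g_s\}$ of it that does not generate a $p$-group. Then
  $s\ge d+2$, and each $g_i$ generates a $p$-group. For the family of
  these cyclic groups, $\Delta(\cH)$ is the boundary of a simplex with
  $s$ vertices. This is a sphere of dimension $s-2\ge d$, contrary to
  the theorem.

  For (ii) we may assume that $\cS_p(G)$ is not empty. Let $\cH$ consist
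  of all nontrivial $p$-subgroups. The order complex of $\cS_p(G)$ is
  covered by the subposets $\{Q:Q\supseteq H_i\}$. The intersection of
  those indexed by $J$ is empty if $J\notin\Delta(\cH)$. Otherwise it
  has the least element $H_J$ and is contractible. By the nerve theorem
  $\cS_p(G)$ is homotopy equivalent to $\Delta(\cH)$.
\end{proof}

\section{Examples}

We begin with the linear groups. Let $q$ be a power of $p$, and write
$e_{ij}(a)$ for the elementary matrices.

\begin{prop}\label{prop:linear}
  Let $n\ge2$ and let $k$ be a field of characteristic $p$.
  \begin{itemize}
  \item[(i)] If $\bF_q\subseteq k$, then $\PSL_n(\bF_q)$ embeds in
    $\Cr_d(k)$ if and only if $d\ge n-1$.
  \item[(ii)] If $p=2$ then $\ed_k(\GL_n(\bF_2))=n-1$.
  \item[(iii)] If $d<n-1$, every homomorphism
    $\SL_n(\bF_q[t])\to\Cr_d(k)$ is trivial.
  \end{itemize}
\end{prop}
\begin{proof}
  The action on $\bP^{n-1}$ embeds $\PSL_n(\bF_q)$ in $\Cr_{n-1}(k)$ in
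  case (i). In case (ii), the function field of $\bP^{n-1}$ is a stable
  subfield of that of the standard representation, and $\GL_n(\bF_2)$
  acts faithfully on it. This gives the upper bounds. The remaining
  assertions are trivial for $n=2$, so let $n\ge3$.

  The $n$ matrices
  \[
    e_{12}(1),\ e_{23}(1),\ \dots,\ e_{n-1,n}(1),\ e_{n1}(1)
  \]
  generate $\SL_n(\bF_p)$, since every $e_{ij}(1)$ is an iterated
  commutator of them. Any $n-1$ of them become upper unitriangular after
  a cyclic permutation of the basis, and so generate a $p$-group.
  Suppose that a quotient $G$ of $\SL_n(\bF_p)$ satisfies the hypotheses
  of Theorem \ref{thm:main} with $d<n-1$. Then $G$ is a $p$-group by
  Corollary \ref{cor:helly}(i), and it is trivial because
  $\SL_n(\bF_p)$ is perfect. This proves the lower bounds in (i) and
  (ii).

  It also shows that a homomorphism as in (iii) kills every
  $e_{ij}(1)$. It then kills $e_{ij}(a)=[e_{il}(a),e_{lj}(1)]$, where
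  $l\ne i,j$, for all $a\in\bF_q[t]$. These matrices generate
  $\SL_n(\bF_q[t])$.
\end{proof}

Part (iii) may be compared with the theorem of Cantat and Xie \cite{CX}
on birational actions of $\SL_n(\bZ)$ in characteristic $0$. Their result
also covers subgroups of finite index and varieties that are not
rational, which ours does not.

Now let $\mathbf G$ be any semisimple group over $\bF_q$, of $\bF_q$-rank
$r\ge1$. Quillen \cite[\S\S2--3]{Quillen} showed that
$\cS_p(\mathbf G(\bF_q))$ is homotopy equivalent to the Tits building. By
the Solomon--Tits theorem this is a wedge of one or more spheres of
dimension $r-1$. The poset is unchanged if we pass to the subgroup
generated by the $p$-elements, or divide by a central subgroup of order
prime to $p$. If $G$ is a group obtained in this way and $k$ has
characteristic $0$ or $p$, Corollary \ref{cor:helly}(ii) shows that
$\ed_k(G)\ge r$, and that $G$ embeds in $\Cr_d(k)$ only if $d\ge r$.

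In characteristic $0$ we are free to choose the prime, and for the
symmetric groups we take $p=2$.

\begin{prop}\label{prop:symmetric}
  Let $k$ be a field of characteristic $0$ or $2$. If $S_n$ embeds in
  $\Cr_d(k)$ then $n\le 2d+2$, and if $A_n$ embeds in $\Cr_d(k)$ then
  $n\le 2d+4$.
\end{prop}
\begin{proof}
  Since $S_{n-2}$ embeds in $A_n$, it is enough to exclude
  $G=S_{2d+3}$. Divide the $2d+3$ letters into a set $A$ of size $d+1$
  and a set $B$ of size $d+2$. Let $\cH$ consist of the subgroups
  generated by the transpositions $(a\,b)$ with $a\in A$ and $b\in B$. A
  set of transpositions generates a $2$-group exactly when they are
  pairwise disjoint. So $\Delta(\cH)$ has dimension $d$, and its
  $d$-simplices are the graphs of the injections $A\to B$.

  A face of codimension one leaves one letter of $A$ and two letters of
  $B$ unused, so it lies in exactly two $d$-simplices. The sum of all
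  $d$-simplices is thus a nonzero cycle mod $2$. It is not a boundary,
  as there are no simplices of higher dimension. Hence
  $\widetilde H^d(\Delta(\cH),\bF_2)\ne0$, and $G$ does not embed in
  $\Cr_d(k)$ by Theorem \ref{thm:main}.
\end{proof}

The same proof applies to birational actions on stably rational varieties
of dimension $d$. One lets $G$ act trivially on the added variables.

The range $m\ge d$ in Theorem \ref{thm:main} cannot be enlarged. In
characteristic $p$ this is shown by $\PSL_{d+1}(\bF_p)$. In
characteristic $0$, let $(S_3)^d$ act on $(\bP^1)^d$ and take two
subgroups of order $2$ in each factor. Then $\Delta(\cH)$ is a join of
$d$ pairs of points, which is a sphere of dimension $d-1$.

Finally, the hypothesis on the characteristic cannot be dropped. In
characteristic $5$ the group $S_5\simeq\PGL_2(\bF_5)$ acts faithfully on
$\bP^1$. For $p=2$ and $d=1$, however, the complex in the proof of
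Proposition \ref{prop:symmetric} is a hexagon.

\end{document}
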